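# Sharp $L^p$ estimates for parabolic equations with measurable coefficients, and the Gehring exponent in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|u_t+\Delta u\|_p\le(p^*-1)\|u_t-\Delta u\|_p$, and that the constant is sharp. We then show, in every dimension, that $u_t-a(t,x)\Delta u=f$ and $u_t-\operatorname{div}(A(t,x)\nabla u)=\operatorname{div}F$ are well posed in $L^p$ for all measurable coefficients between $1/K$ and $K$ exactly when $\frac{2K}{K+1}<p<\frac{2K}{K-1}$. Both endpoint regularity theorems are proved. By a related truncation argument, the derivative of a $K$-quasiregular map in $\mathbb R^3$ belongs locally to weak $L^{3K/(K-1)}$, the conjectured sharp exponent.

## 1. Introduction

Stinga and Torrea [ST] use Calderón–Zygmund theory to prove strong and weak type estimates for
$$u_t-a^{ij}(t)\partial_{ij}u+u=f.\tag{1}$$
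Their coefficients are measurable in $t$ and independent of $x$. For coefficients measurable in both variables, such estimates can fail. For the equations studied here, the admissible range of $p$ is governed by the exact norm of a parabolic singular integral, which we compute.

Throughout, $1<p<\infty$, $K>1$, and
$$p^*=\max\Big(p,\frac p{p-1}\Big),\qquad k=\frac{K-1}{K+1},\qquad p_-=\frac{2K}{K+1},\qquad p_+=\frac{2K}{K-1}.$$
Thus $k(p^*-1)<1$ if and only if $p_-<p<p_+$. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|A\|$ for the operator norm of a matrix.

### Previous results

**Parabolic equations.** For measurable coefficients in divergence form, Giaquinta and Struwe [GS] proved gradient integrability with some exponent above $2$. For $u_t=a(t,x)u_{xx}+f$, Krylov [Kr] proved solvability for $p$ near $2$ and gave counterexamples for $p<3/2$ and $p>3$.

The best result I know for that equation is due to Dong and Li [DL]. For $1/K\le a\le K$ they prove solvability when $|p-2|<c/K$, with a small absolute constant $c$, and failure of the estimate at $p_\pm$. They leave the exact range open.

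Krylov and Priola [KP] obtained dimension-free $L^p$ estimates for coefficients depending only on $t$. Lamberton [La] proved maximal regularity for symmetric Markov semigroups. Neither result identifies a sharp constant.

**Elliptic equations and mappings.** The sharp planar theory is due to Astala [As] and to [LN, AIS, PV]. Agazzi et al. [A+] recently proved Iwaniec's conjecture that the Beurling transform has norm $p^*-1$. They announce extensions to differential forms, to elliptic equations in all dimensions, and to quasiconformal maps in *even* dimensions.

Gehring [Ge] proved higher integrability of quasiconformal maps in $\mathbb R^n$. The conjectured exponent for outer distortion $K$ is $nK/(K-1)$; see [IM]. To my knowledge it was not known in any odd dimension $n\geq3$.

### New results

**Theorem A (constants).**

(i) For $n\ge1$ and $u\in C_c^\infty(\mathbb R^{1+n})$,
$$\|u_t+\Delta u\|_p\le(p^*-1)\|u_t-\Delta u\|_p,$$
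and the constant is best possible. The inequality remains true when $\Delta$ is replaced by any self-adjoint $\mathcal L\le0$ on a $\sigma$-finite $L^2$ space whose semigroup is $L^1$-contractive, for $u$ with $u,u_t,\mathcal Lu\in L^2$.

(ii) Let $a(t)$ be bounded, measurable and symmetric, with $a(t)\ge\Lambda I$ and $\Lambda>0$. For $f\in L^2(\mathbb R^{1+n})$, the solution of (1) satisfies
$$\Lambda\|\nabla^2u\|_p\le(p^*-1)\|f\|_p,\qquad \lambda\,|\{\Lambda|\nabla^2u|>\lambda\}|\le2\|f\|_1 .$$

In the next two theorems, $a(t,x)\in[1/K,K]$ is a measurable scalar function. Also, $A(t,x)$ is a measurable field of linear maps on $\mathbb R^{N\times n}$ with
$$|A\xi-\xi|\le k|A\xi+\xi|\quad\text{for all }\xi.\tag{2}$$
Symmetric $A$ with $K^{-1}\le A\le K$ satisfy (2). Every bounded, uniformly positive $A$, symmetric or not, satisfies (2) for some $K$.

**Theorem B (the exact range).** Let $n,N\ge1$, $Q=(0,t_0)\times\mathbb R^n$ with $t_0<\infty$, and $p_-<p<p_+$. Put $C_{p,K}=p^*/(1-k(p^*-1))$.

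(i) For $f\in L^p(Q)$, the problem $u_t-a\Delta u=f$, $u(0)=0$, has a unique solution in $W^{1,2}_p(Q)$, and
$$\max(\|u_t\|_p,\|\Delta u\|_p)\le C_{p,K}\|f\|_p .$$

(ii) For $F\in L^p(Q)$, the system $u_t-\operatorname{div}(A\nabla u)=\operatorname{div}F$, $u(0)=0$, has a unique solution in $L^p(0,t_0;W^{1,p})$, and
$$\|\nabla u\|_p\le C_{p,K}\|F\|_p .$$

Conversely, let $n\geq1$ and $p\notin(p_-,p_+)$. Then there is a coefficient $a$ for which both estimates (the second with $A=aI$) fail on $C_c^\infty(Q)$, whatever the constant.

For $n=1$ this completes the answer to the question studied in [Kr, DL].

**Theorem C (endpoints).** On any open subset of $\mathbb R^{1+n}$ the following hold.

(i) If $u\in W^{1,2}_{p_-,\mathrm{loc}}$ and $u_t=a\Delta u$, then $u_t,\Delta u\in L^{p_+,\infty}_{\mathrm{loc}}$.

(ii) If $u,\nabla u\in L^{p_-}_{\mathrm{loc}}$ and $u_t=\operatorname{div}(A\nabla u)$ in distributions, then $\nabla u\in L^{p_+,\infty}_{\mathrm{loc}}$.

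The example in [DL, Theorem 2.2] shows that weak $L^{p_+}$ cannot be replaced by $L^{p_+}$.

**Theorem D (the Gehring exponent in $\mathbb R^3$).** Let $U\subset\mathbb R^3$ be open. If $f\in W^{1,3}_{\mathrm{loc}}(U;\mathbb R^3)$ satisfies $\|Df\|^3\le K\det Df$ a.e., then
$$Df\in L^{3K/(K-1),\,\infty}_{\mathrm{loc}}(U).$$

The map $x|x|^{1/K-1}$ shows that this is sharp. I do not treat odd $n\ge5$, or the variants of the conjecture for inner or maximal dilatation.

**Sources of the method.** Section 2 uses an obstacle decomposition going back to Brezis and Strauss [BS]. Ouyang, Spector and Stockdale [OSS] used such a decomposition to prove weak type bounds; see also [BSD]. The new point is that it gives the full Burkholder inequality, for generators that need be neither symmetric nor local. Section 6 combines a vector-valued version of the projection lemma in [A+] with a new cubic inequality.

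We repeatedly use that the derivatives of a Sobolev function vanish a.e. on its zero set.

## 2. From an $L^2$ bound to Burkholder's inequality

For vectors $\alpha,\beta$ put $s=|\alpha|+|\beta|$ and $d=|\beta|-|\alpha|$. The Burkholder–Šverák function is
$$L_\lambda(\alpha,\beta)=d\min(s,\lambda)-\lambda(s-\lambda)_+=\begin{cases}|\beta|^2-|\alpha|^2,&s\le\lambda,\\ \lambda^2-2\lambda|\alpha|,&s>\lambda.\end{cases}$$
It is continuous, and $|L_\lambda|\le2\min(s^2,\lambda s)$. The function $L=L_1$ has three further properties:

- **(L1)** $L(\alpha,\beta)\le1-2|\alpha|$.
- **(L2)** $L(\alpha,\beta)\le|\beta|^2-|\alpha|^2$ if $|\alpha|\le1$.
- **(L3)** $L(\alpha+h,\beta+h')\le L(\alpha,\beta)+2|h|$ if $|h'|\le|h|$.

The first two follow by comparing $|\beta|^2$ with $(1-|\alpha|)^2$. For the third, view $L$ as a function of $(|\alpha|,|\beta|)$. The moduli of its two partial derivatives have sum at most $2$.

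Let $(X,\mu)$ be $\sigma$-finite, and let $V,W$ be Euclidean spaces.

**Theorem 1.** Let $P_\tau=e^{-\tau H}$ be a strongly continuous contraction semigroup on $L^2(X;V)$ that also contracts the $L^1(X;V)$ norm. Let $T:\operatorname{dom}H\to L^2(X;W)$ be linear. Suppose that for every $w\in\operatorname{dom}H$,
$$\|Tw\|_2\le\|Hw\|_2,\qquad |Tw|\le|Hw|\ \text{ a.e. on }\{w=0\}.\tag{3}$$
Then $\int L_\lambda(Hu,Tu)\,d\mu\le0$ for all $u\in\operatorname{dom}H$ and $\lambda>0$.

*Proof.* By scaling take $\lambda=1$. The hypotheses persist when $H$ is replaced by $H+\varepsilon$. The conclusion passes to the limit $\varepsilon\to0$ by dominated convergence. So we may assume $\langle Hw,w\rangle\ge\varepsilon\|w\|_2^2$. Put $f=Hu$.

*Step 1: the decomposition.* We find $w\in\operatorname{dom}H$ and $g\in L^2$ with
$$f=g+Hw,\qquad|g|\le1,\qquad g=w/|w|\ \text{ on }\Omega:=\{w\ne0\}.\tag{4}$$
Let $\gamma_\delta(w)=w/\max(\delta,|w|)$. The map $w\mapsto w-\delta\gamma_\delta(w)$ is $1$-Lipschitz. Hence
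$$w\mapsto(1+\delta H)^{-1}\big(\delta f+w-\delta\gamma_\delta(w)\big)$$
is a strict contraction of $L^2$. Its fixed point $w_\delta$ satisfies $Hw_\delta+g_\delta=f$, where $g_\delta=\gamma_\delta(w_\delta)$.

Write $w_\delta=z_\delta+\delta g_\delta$. The function $z_\delta$ vanishes outside $\{|w_\delta|>\delta\}$, so it is integrable. Also $z_\delta\cdot g_\delta=|z_\delta|$ and $|g_\delta|\le1$. Therefore
$$\langle w_\delta-P_\tau w_\delta,g_\delta\rangle\ge\|z_\delta\|_1-\|P_\tau z_\delta\|_1+\delta\langle g_\delta-P_\tau g_\delta,g_\delta\rangle\ge0 .$$
It follows that $\langle Hw_\delta,g_\delta\rangle\ge0$, and so $\|g_\delta\|_2\le\|f\|_2$. Since $(g_\delta-g_{\delta'})\cdot(z_\delta-z_{\delta'})\ge0$,
$$\varepsilon\|w_\delta-w_{\delta'}\|_2^2\le-\langle g_\delta-g_{\delta'},w_\delta-w_{\delta'}\rangle\le2(\delta+\delta')\|f\|_2^2 .$$
Along a sequence $\delta\to0$, we get $w_\delta\to w$ in $L^2$ and a.e., and $g_\delta\rightharpoonup g$. The graph of $H$ is weakly closed, and $g_\delta\to w/|w|$ a.e. on $\Omega$. This proves (4). Moreover $\mu(\Omega)\le\|g\|_2^2<\infty$, so $w\in L^1$.

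*Step 2: Kato's inequality.* Let $b_\tau=(w-P_\tau w)/\tau$, which tends to $Hw=f-g$ in $L^2$. We have
$$\int_\Omega b_\tau\cdot g-\int_{\Omega^c}|b_\tau|\ge\frac{\|w\|_1-\|P_\tau w\|_1}{\tau}\ge0 .$$
By Fatou's lemma,
$$\int_{\Omega^c}|Hw|\le\int_\Omega(f-g)\cdot g\le\int_\Omega(|f|-1).\tag{5}$$

*Step 3: conclusion.* Put $v=u-w$, so that $Hv=g$. On $\Omega^c$, properties (3), (L3) and (L2) give
$$L(f,Tu)\le|Tv|^2-|g|^2+2|Hw|.$$
On $\Omega$ use (L1). By (5), and since $|g|=1$ on $\Omega$,
$$\int L(f,Tu)\le\int_{\Omega^c}(|Tv|^2-|g|^2)-\mu(\Omega)\le\|Tv\|_2^2-\|Hv\|_2^2\le0.\qquad\square$$

The passage to $L^p$ is classical [BM]. We include it for completeness.

**Lemma 2.** Let $f,g\in L^2$ satisfy $\int L_\lambda(f,g)\le0$ for all $\lambda>0$. Then
$$\lambda\,\mu\{|f|+|g|>\lambda\}\le2\|f\|_1,\qquad\|g\|_p\le\frac1{p-1}\|f\|_p\quad(1<p<2).$$

*Proof.* The first bound follows from $L_\lambda\ge\lambda^2\mathbf 1_{s>\lambda}-2\lambda|\alpha|$.

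For the second, assume $f\in L^p$ and put $c=1/(p-1)$. Direct integration gives
$$\int_0^\infty\lambda^{p-3}L_\lambda(\alpha,\beta)\,d\lambda=\frac2{p(2-p)}\,(|\beta|-c|\alpha|)\,s^{p-1}.$$
The negative part of $L_\lambda$ is at most $\min(|\alpha|^2,2\lambda|\alpha|)$. So we may exchange the integrals, and obtain $\int(|g|-c|f|)(|f|+|g|)^{p-1}\le0$.

It remains to use
$$(r-c)(1+r)^{p-1}\ge p^{p-2}(r^p-c^p)\qquad(r\ge0).$$
The difference of the two sides vanishes at $r=c$. Its derivative is $pr^{p-1}\big[(r/(1+r))^{2-p}-p^{p-2}\big]$, which has the sign of $r-c$. $\square$

*Remark.* Taking $H=-\Delta$ and $T=dd^*-d^*d$ on forms, and using duality, gives the bound $p^*-1$ for the Beurling–Ahlfors operator in every dimension. This is proved in [A+] for the plane and announced there in general. I claim no priority for it.

## 3. The upper bounds in Theorem A

**Part (i).** The semigroup $P_\tau u(t)=e^{\tau\mathcal L}u(t-\tau)$ contracts $L^1$ and $L^2$. Apply the Fourier transform in $t$ and the spectral theorem. They show that $H=\partial_t-\mathcal L$ has domain $\{u:u,u_t,\mathcal Lu\in L^2\}$ and dense range. They also show that $T=\partial_t+\mathcal L$ equals $SH$, where $S$ is the unitary multiplier
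$$\frac{i\omega-\zeta}{i\omega+\zeta},\qquad\zeta\in\operatorname{spec}(-\mathcal L).$$
On $\{w=0\}$ we have $w_t=0$ a.e., so $|Tw|=|Hw|$ there. Thus Theorem 1 applies.

The operator $S^*=S^{-1}$ is $S$ conjugated by time reversal. By density,
$$\int L_\lambda(f,Sf)\le0,\qquad\int L_\lambda(Sf,f)\le0\qquad(f\in L^2,\ \lambda>0).\tag{6}$$
Lemma 2 and duality give
$$\|S\|_{L^p\to L^p}\le p^*-1.\tag{7}$$

**Part (ii).** We use the semigroup of [ST, Lemma 2.3(v)]:
$$\widehat{P_\tau f}(t,\xi)=\exp\Big(-\tau-\int_{t-\tau}^ta(r)\xi\cdot\xi\,dr\Big)\hat f(t-\tau,\xi).$$
It is a time shift followed by convolution with a Gaussian of mass $e^{-\tau}$. So it contracts $L^1$ and $L^2$.

The solution of (1) is $u=H^{-1}f=\int_0^\infty P_\tau f\,d\tau$. Young's inequality in $t$ gives
$$\Lambda|\xi|^2\|\hat u(\cdot,\xi)\|_{L^2_t}\le\|\hat f(\cdot,\xi)\|_{L^2_t}.$$
Hence $T=\Lambda\nabla^2$ satisfies (3). This proves the weak type bound and the case $p\le2$.

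The adjoint of $\Lambda\nabla^2H^{-1}$ is $T'(H^*)^{-1}$, acting on matrix fields, with $T'G=\Lambda\sum\partial_{ij}G_{ij}$. After time reversal, $H^*$ has the same form as $H$, and $T'$ satisfies (3) by the same estimate. Duality gives the case $p>2$. $\square$

**Two parabolic singular integrals.** From now on $H=\partial_t-\Delta$. Put
$$T_0=\partial_t+\Delta,\qquad T_1=H+2\nabla\operatorname{div},\qquad S_j=T_jH^{-1},$$
where $T_1$ acts row by row on $\mathbb R^{N\times n}$-valued functions.

The symbol of $S_1$ equals $(i\omega-|\xi|^2)/(i\omega+|\xi|^2)$ on the span of $\xi$, and $1$ on $\xi^\perp$. So $S_1$ is unitary, and its adjoint is obtained by time reversal. Also $T_1w=0$ a.e. on $\{w=0\}$. Hence **(6) and (7) hold for both $S_0$ and $S_1$**.

By the classical theory [Jo, LSU], each $S_j$ is a constant matrix plus a principal value convolution. The kernel is supported in $t\ge0$ and bounded by $C\rho^{-n-2}$, where $\rho=|t|^{1/2}+|x|$.

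## 4. Measurable coefficients

### Proof of Theorem B (i) and (ii)

Let $\mathcal Gh$ solve $Hu=h$, $u(0)=0$. Then $\mathcal G$ is a bijection from $L^p(Q)$ onto $\{u\in W^{1,2}_p(Q):u(0)=0\}$ [LSU]. With $h$ extended by zero, $T_j\mathcal Gh=S_jh$ on $Q$.

(i) For $u=\mathcal Gh$ we have $u_t=\frac12(S_0h+h)$ and $\Delta u=\frac12(S_0h-h)$. The equation becomes
$$h-\frac{a-1}{a+1}\,S_0h=\frac{2f}{a+1}.$$

(ii) Write the system as $Hu=\operatorname{div}h$, with $h=(A-I)\nabla u+F$. By uniqueness for the heat equation, $u=\operatorname{div}\mathcal Gh$, and so $\nabla u=\frac12(S_1h-h)$. The problem is therefore equivalent to
$$h-(A-I)(A+I)^{-1}S_1h=2(A+I)^{-1}F.$$
Here $\|(A+I)^{-1}\|\le1$, because (2) implies $A\xi\cdot\xi\ge0$.

In both cases the coefficient of $S_jh$ has norm at most $k$. By (7) and the Neumann series there is a unique solution $h\in L^p(Q)$. Its norm is at most $2/(1-k(p^*-1))$ times that of the datum. Finally, $\frac12\|S_jh\pm h\|_p\le\frac{p^*}2\|h\|_p$. $\square$

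### The endpoints

The endpoints need the full strength of (6).

**Lemma 3.** Let $S\in\{S_0,S_1\}$ and $s=|f|+|Sf|$.

(a) If $f\in L^{p_-}+L^2$ and $|f|\le k|Sf|$, then $f=0$.

(b) If $f\in L^2$ and $|f|\le k|Sf|+h$ with $h\ge0$, then
$$\sup_{\lambda>0}\lambda^{p_+}|\{s>\lambda\}|\le C_K\int h\,s^{p_+-1}.$$

*Proof.* Put $d=|Sf|-|f|$.

(a) The first inequality in (6) extends to $L^{p_-}+L^2$ by approximation, using (7) and $|L_\lambda|\le2\min(s^2,\lambda s)$. Let
$$\Psi(\lambda)=\int\big(s^2-(s-\lambda)_+^2\big),\qquad\text{so that}\qquad\Psi'(\lambda)=2\int(s-\lambda)_+ .$$
We have $d\ge s/K$ and $s\min(s,\lambda)=s^2-(s-\lambda)_+^2-\lambda(s-\lambda)_+$. So (6) gives $\Psi\le\frac{K+1}2\lambda\Psi'$. Equivalently, $\lambda^{p_--2}\Psi(\lambda)$ is nondecreasing.

For $\lambda\ge1$, the integrand of $\lambda^{p_--2}\Psi(\lambda)$ is at most $2\min(s^2,s^{p_-})\in L^1$. It tends to $0$ pointwise as $\lambda\to\infty$. Hence $\Psi\equiv0$, and $f=0$.

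(b) Add $\int sd=0$ to the second inequality in (6). This gives
$$\int(s-\lambda)_+(d-\lambda)\le0 .$$
Now $d\ge s/K-2h$. For $\Phi(\lambda)=\int(s-\lambda)_+^2$ we obtain
$$\Phi+\tfrac{K-1}2\lambda\Phi'\le2K\int h\,(s-\lambda)_+ .$$
Multiply by $\lambda^{p_+-3}$ and integrate from $0$, using $p_+-2=2/(K-1)$. The result is $\lambda^{p_+-2}\Phi(\lambda)\le C_K\int hs^{p_+-1}$. Since $\Phi(\lambda)\ge\lambda^2|\{s>2\lambda\}|$, the claim follows. $\square$

### Proof of Theorem C

In case (i) put $f=Hu$, $g=T_0u$ and $j=0$. In case (ii) put $f=(A-I)\nabla u$, $g=(A+I)\nabla u$ and $j=1$. In both cases
$$f,g\in L^{p_-}_{\mathrm{loc}},\qquad Hg=T_jf,\qquad f=\nu g\ \text{ with }\|\nu\|\le k .$$
It suffices to show that $g\in L^{p_+,\infty}_{\mathrm{loc}}$. Write $S=S_j$.

Fix a relatively compact open subset $U$ of the domain, and replace $f$ by $f\mathbf 1_U$. Then $g-Sf$ solves the heat equation in $U$, so it is smooth there. Given $\eta\in C_c^\infty(U)$, set $\nu=0$ outside $\operatorname{supp}\eta$. Then
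$$(I-\nu S)(\eta f)=\nu E,\qquad E=\eta(g-Sf)+\big(\eta Sf-S(\eta f)\big).\tag{8}$$
The commutator in $E$ has kernel bounded by $C\rho^{-n-1}$. The part of $f$ away from $\operatorname{supp}\eta$ contributes a bounded function on $\operatorname{supp}\eta$. So by Young's inequality,
$$f\in L^q_{\mathrm{loc}}(U)\ \Longrightarrow\ E\in L^r(\operatorname{supp}\eta)\quad\text{whenever }\ \frac1r>\frac1q-\frac1{n+2}.\tag{9}$$

First take $q=p_-$, and choose $r\in(p_-,2]$ allowed by (9). The Neumann series gives $f_1\in L^r$ with $(I-\nu S)f_1=\nu E$. Lemma 3(a), applied to $\eta f-f_1$, shows that $\eta f=f_1$. As $\eta$ is arbitrary, $f\in L^r_{\mathrm{loc}}(U)$.

Next let $p_-<q<r<p_+$ be as in (9). The Neumann series converges in both $L^q$ and $L^r$, and its sum is $\eta f$. After finitely many such steps, $f\in L^q_{\mathrm{loc}}(U)$ for every $q<p_+$.

Now (9) gives $E\in L^r(\operatorname{supp}\eta)$ for some $r>p_+$. Also $s=|\eta f|+|S(\eta f)|$ lies in $L^q$ for all $1<q<p_+$. By Hölder's inequality, $\int|\nu E|\,s^{p_+-1}<\infty$. Lemma 3(b) yields $S(\eta f)\in L^{p_+,\infty}$. Since $\eta g=S(\eta f)+E$, the theorem follows. $\square$

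## 5. Sharpness in Theorems A and B

We use a staircase laminate, as in [AFS, DL]. The case $p=2$ is trivial. Otherwise put
$$c=1-2/p,\qquad e(\alpha,\beta)=\min(|\alpha-c\beta|,|\beta-c\alpha|).$$

**Lemma 4.** For every $\varepsilon>0$ there is $u\in C_c^\infty(\mathbb R^2)$ with
$$\|e(u_t,u_{xx})\|_p<\varepsilon\,\big\||u_t|+|u_{xx}|\big\|_p .$$

*Proof.* Call a probability measure on $\mathbb R^2$ a laminate if it arises from $\delta_0$ by finitely many mean-preserving splittings of an atom along a coordinate direction. We first show that every laminate is a weak limit of laws of uniformly bounded pairs $(u_t,u_{xx})$, with $u$ smooth and periodic.

Argue by induction, and let $u$ approximate the laminate before a splitting. Choose a smooth cutoff $b$ on $\mathbb R^2$, equal to $1$ near the atom to be split and $0$ near the others. Choose a smooth periodic $\phi$ of mean zero whose law approximates the two-point displacement. Let $\phi_1,\phi_2$ be periodic with $\phi_1'=\phi_2''=\phi$. Add to $u$ the function
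$$M^{-1}b(u_t,u_{xx})\,\phi_1(Mt)\qquad\text{or}\qquad M^{-2}b(u_t,u_{xx})\,\phi_2(Mx).$$
Up to a uniform error $O(1/M)$, this adds $b\,\phi(M\cdot)$ to the chosen coordinate and leaves the other unchanged. Let the integer $M$ tend to infinity, and then improve the two approximations.

Now we build the laminate. Fix an integer $j_0>p$ and split $\delta_0$ into the four points $(\pm j_0,\pm j_0)$. For $j_0\le j<J$, split
$$(j,j)\to(cj,j),\ (j+1,j),\qquad\text{then}\qquad(j+1,j)\to(j+1,c(j+1)),\ (j+1,j+1).$$
The mass $m_j$ that reaches $(j,j)$ satisfies
$$\frac{m_{j+1}}{m_j}=\frac j{j+p/2}\cdot\frac{j+1-p/2}{j+1}=1-\frac pj+O(j^{-2}).$$
So $m_j\asymp j^{-p}$, and step $j$ leaves mass $\asymp j^{-p-1}$ on $\{e=0\}$. Thus the integral of $e^p$ stays bounded as $J\to\infty$, while that of $(|\alpha|+|\beta|)^p$ grows like $\log J$.

This gives a periodic example. Multiplying it by a cutoff $\chi(t/R,x/R)$, with $R$ large, gives compact support. $\square$

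On $\{e=0\}$ we have $|\alpha+\beta|=(p-1)|\alpha-\beta|$. So the ratio $\|u_t+u_{xx}\|_p/\|u_t-u_{xx}\|_p$ can be made arbitrarily close to $p-1$. Reversing time gives its reciprocal. For $n>1$ use $U=u(t,x_1)\chi(x'/R)$ with $R$ large. This completes the proof of Theorem A.

If $p\notin(p_-,p_+)$, then $1/K\le|c|<1$. Reverse time if $c<0$. Lemma 4 then gives $u$ and a measurable $a$ with values in $\{|c|,1/|c|\}$ for which $\|u_t-au_{xx}\|_p/\|u_{xx}\|_p$ is arbitrarily small. The same holds for $\|U_t-a\Delta U\|_p/\|\Delta U\|_p$.

The function $v=\partial_1U$ solves $v_t-\operatorname{div}(a\nabla v)=\operatorname{div}F$ with $F=U_te_1-a\nabla v$. The ratio $\|F\|_p/\|\nabla v\|_p$ is also arbitrarily small.

By parabolic rescaling and translation, place a sequence of these examples on disjoint subsets of $Q$. This defines a single coefficient $a$ and completes the proof of Theorem B.

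## 6. Proof of Theorem D

For $3\times3$ matrices $A,Z$ put
$$G(A,Z)=\det A-\det Z-\tfrac12(A-Z):(Z+\operatorname{cof}Z).$$
Define
$$F_0(A)=\min_{|Z|^2=3}G(A,Z),\qquad F(A)=\begin{cases}\min(F_0(A),0),&|A|^2\le3,\\F_0(A),&|A|^2>3.\end{cases}$$
Since $G(A,A)=0$, the two formulas for $F$ agree when $|A|^2=3$. Hence
$$|F(A)-F(A')|\le C(1+|A|+|A'|)^2|A-A'|.\tag{10}$$

**Lemma 5.** We have $F(A)=0$ if $\|A\|\le1/4$. If $\det A\ge0$ and $r=\|A\|$, then
$$F(A)\ge\mathbf 1_{r>1}\big[(1-r^{-2})\det A-2(r-1)\big].$$

*Proof.* Let $|Z|^2=3$. Then
$$G(A,Z)=\det A+\theta-A:M,\qquad\theta=\tfrac12(3+\det Z)\in[1,2],\qquad M=\tfrac12(Z+\operatorname{cof}Z).$$
Write $Z=R\operatorname{diag}(s_1,s_2,s_3)R'$ with $R,R'\in SO(3)$ and real $s_i$. The singular values of $M$ are the $|m_i|$, where $2m_i=s_i+s_js_l$ and $\{i,j,l\}=\{1,2,3\}$. We claim that
$$|m_i|\le1,\qquad|m_i|+|m_j|\le\theta\quad(i\ne j).\tag{11}$$
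The first bound follows from $2|m_i|\le|s_i|+\frac12(3-s_i^2)\le2$.

For the second, note that changing the signs of two of the $s_i$ preserves $\theta$ and changes the signs of the corresponding $m_i$. So it suffices to show that $P:=2(\theta-m_1-m_2)\ge0$.

Put $\epsilon_i=s_i-1$. The constraint $|Z|^2=3$ reads $\frac12|\epsilon|^2=-(\epsilon_1+\epsilon_2+\epsilon_3)$, and it gives
$$P=\tfrac12|\epsilon|^2+s_3\epsilon_1\epsilon_2 .$$
There are three cases.

- If $|s_3|\le1$, then $P\ge0$ is clear.
- If $s_3>1$, then $\epsilon_3>0$ and $\epsilon_1\epsilon_2\ge-\frac12|\epsilon|^2\ge\epsilon_1+\epsilon_2$. Hence
$$P=\tfrac12(\epsilon_1+\epsilon_2)^2+\tfrac12\epsilon_3^2+\epsilon_3\epsilon_1\epsilon_2\ge\tfrac12(\epsilon_1+\epsilon_2+\epsilon_3)^2 .$$
- If $s_3=-b<-1$, then $s_1^2+s_2^2<2$, so $|\epsilon_1\epsilon_2|\le4$. Hence
$$P\ge\tfrac12(1+b)^2-4(b-1)=\tfrac12(b-3)^2 .$$

This proves (11). In particular $G\ge1-3\|A\|-\|A\|^3>0$ when $\|A\|\le1/4$, which gives the first assertion.

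The function $\lambda_1\lambda_2\lambda_3+\theta-\sum\lambda_i|m_i|$ is affine in each $\lambda_i$. By (11) it is nonnegative at the vertices of $[0,1]^3$, hence on the whole cube. Von Neumann's trace inequality now gives
$$A:M\le\theta+\det A\qquad\text{if }\|A\|\le1\text{ and }\det A\ge0.$$
This settles the case $r\le1$. For $r>1$, apply it to $A/r$:
$$G(A,Z)\ge(1-r^{-2})\det A-(r-1)\theta\ge(1-r^{-2})\det A-2(r-1).$$
If moreover $|A|^2\le3$, then $\det A\le1$ and the right side is at most $0$. So the bound holds for $F$ in both cases of its definition. $\square$

**Lemma 6.** If $v\in W^{1,3}(\mathbb R^3;\mathbb R^3)$ has compact support, then $\int F(Dv)\le0$.

*Proof.* By (10) we may assume that $v$ is smooth. Regard it as a map on a large torus. For $N>0$, let $w\in W^{1,6}$ minimize the convex functional
$$\int\tfrac12|w-v|^2+N\big(|Dw|^2-3\big)_+^3 .$$
Put $A=Dv$, $Z=Dw$ and $\sigma=6N(|Z|^2-3)_+^2Z\in L^{6/5}$. Comparison with the zero map gives
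$$\int(|Z|^2-3)_+^3\le C_v/N.\tag{12}$$

The Euler–Lagrange equation is $w-v=\operatorname{div}\sigma$. For a difference quotient $\partial^h$ in the direction $e_i$, it yields
$$\int\partial^h\sigma:\partial^hZ=\int\partial^h(v-w)\cdot\partial^hw.\tag{13}$$
The integrand on the left is nonnegative by convexity. Let $h\to0$ and sum over $i$ to get
$$\int(A-Z):Z\ge0.$$
On the torus $\int\det A=\int\det Z=0$. Also $\int(A-Z):\operatorname{cof}Z=0$, because $\operatorname{div}\operatorname{cof}Z=0$. Therefore
$$\int G(A,Z)\le0.\tag{14}$$

Next we show that $Z=A$ a.e. on $\{|Z|^2\le3\}$. We have $\partial^h\sigma=\mathcal H\,\partial^hZ$, where $\mathcal H$ is an average of Hessians of the penalty term. It is positive semidefinite, with $\|\mathcal H\|\le CN(|Z|+|Z(\cdot+he_i)|)^4$. Hence
$$|\partial^h\sigma|\le\|\mathcal H\|^{1/2}(\partial^h\sigma:\partial^hZ)^{1/2}.$$
Uniformly in $h$, the first factor is bounded in $L^3$, and by (13) the second is bounded in $L^2$. So $\sigma\in W^{1,6/5}$. Consequently $w-v=\operatorname{div}\sigma=0$ a.e. on $\{\sigma=0\}=\{|Z|^2\le3\}$, and $Z=A$ a.e. there.

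On that set, $G(A,Z)=0\ge F(A)$. On its complement, comparison with $\sqrt3\,Z/|Z|$ gives
$$G(A,Z)\ge F(A)-C_v|Z|\,(|Z|^2-3).$$
Insert these bounds in (14) and let $N\to\infty$, using (12). $\square$

**End of the proof.** Put $p=3K/(K-1)$. Quasiregular maps are continuous [Re], so $f$ is locally bounded. Fix $0\le\eta\in C_c^\infty(U)$ and put $a=\eta\|Df\|\in L^3$. The difference $D(\eta f)-\eta Df$ is bounded.

Let $\lambda\geq\lambda_0$, with $\lambda_0$ large. By Lemma 5, both $F(D(\eta f)/\lambda)$ and $F(\eta Df/\lambda)$ vanish on $\{a\le\lambda/8\}$. Elsewhere they differ by at most $Ca^2/\lambda^3$, by (10). Lemma 6 therefore gives
$$\int F(\eta Df/\lambda)\le C\lambda^{-3}\int_{\{a>\lambda/8\}}a^2 .$$

Let $r=a/\lambda$ and $\vartheta(r)=(r-1)_+^2(r+2)$. Lemma 5, the distortion inequality and the identity $1/K=1-3/p$ give
$$F(\eta Df/\lambda)\ge\mathbf 1_{r>1}\Big[\frac{r^3-r}K-2(r-1)\Big]=\vartheta(r)-\frac{r\vartheta'(r)}p .$$
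So $\Theta(\lambda)=\int\vartheta(a/\lambda)$ satisfies
$$p\,\Theta+\lambda\Theta'\le C\lambda^{-3}\int_{\{a>\lambda/8\}}a^2 .$$

Let $3<q\le p$. Since $\Theta\ge0$, we may replace $p$ by $q$ on the left. Multiplying by $\lambda^{q-1}$ and integrating gives
$$\lambda^q\Theta(\lambda)\le\lambda_0^q\Theta(\lambda_0)+C\int a^{q-1}.$$
We also have $\Theta(\lambda)\ge4|\{a>2\lambda\}|$, and $a$ has compact support. Thus $a\in L^{q-1}$ implies $a\in L^{q,\infty}$. Starting from $a\in L^3$, finitely many steps give $a\in L^{p,\infty}$. $\square$
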